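\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\LT}{\mathrm{LT}}
\newcommand{\cc}{{\circ\circ}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator*{\colim}{colim}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{rmk}[equation]{Remark}
\newtheorem*{rmk*}{Remark}
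\newtheorem*{conjecture*}{Conjecture}

\title[Chromatic splitting up to bounded torsion]{Chromatic splitting up to bounded torsion\\ via the Hodge-Tate period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Hopkins' Chromatic Splitting Conjecture predicts the correct $K(t)$-localization of the $K(h)$-local sphere, for all heights $t\le h$ and all primes $p$, up to an error whose homotopy groups are killed by a single power of $p$. Up to the same kind of error, the $K(h)$-local sphere has a finite tower whose layers are the conjectured summands. We also compute the rational homotopy groups of all iterated localizations of the sphere. The proof passes from Lubin-Tate space to Drinfeld's symmetric space and then to its compactification $\PP^{h-1}$, whose boundary carries the formal groups of lower height.
\end{abstract}
\maketitle
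\setcounter{section}{-1}

\section{Introduction}
\subsection{Statement of main results}
Hopkins' Chromatic Splitting Conjecture describes the $K(h)$-local sphere as seen from lower heights. For a finite set $A$ of positive integers, put $d_A=\sum_{i\in A}(2i-1)$, and set $\max\emptyset=0$.

\begin{conjecture*}[Hopkins, {\cite[Conjecture 4.2]{Hov95}}]
There are classes $\zeta_i\in\pi_{1-2i}L_{K(h)}S^0$ for $1\le i\le h$, whose products $\zeta_A$ induce an equivalence
\[
L_{h-1}S^0_p\vee\bigvee_{\emptyset\ne A\subseteq\{1,\dots,h\}}\Sigma^{-d_A}L_{h-\max A}S^0_p\simeq L_{h-1}L_{K(h)}S^0 .
\]
In particular, $L_{K(t)}L_{K(h)}S^0$ is free over $L_{K(t)}S^0$ on the $\zeta_A$ with $A\subseteq\{1,\dots,h-t\}$, for $1\le t\le h$.
\end{conjecture*}

The conjecture holds at height $1$, and at height $2$ for odd primes \cite{SY,GHM}. At $h=p=2$ it fails because of two extra Moore spectra \cite{Bea,BGH}. The Chromatic Vanishing Conjecture, which says that $H^*_c(\G_h;\pi_0E_h)$ comes from the constants, arose as the algebraic input to that computation. Culver and Zhang \cite{CZ} proved part of it in homological degree $0$ when $(p-1)\nmid h$. They reduced the rest of that degree to Greek letter computations that are unavailable for $h\ge3$.

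Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} avoided such computations by using the isomorphism between the Lubin-Tate and Drinfeld towers. They proved the Vanishing Conjecture up to bounded torsion and computed $L_0L_{K(h)}S^0$. This is the case $t=0$ of the splitting problem, and it involves only internal degree $0$. The case $t=h-1$ is studied in \cite{BMR} through a two-tower isomorphism in characteristic $p$. On the negative side, the conjectured wedge decomposition is false at height $3$ for $p\ge5$ \cite{OAI1}, and even the unit need not split off \cite{OAI2}.

We treat every $t$, $h$ and $p$. Call a map of spectra an \textbf{isogeny} if its cofiber $C$ satisfies $p^N\pi_*C=0$ for some $N$. The exponent $N$ must be independent of the degree.

\begin{thm*}[A]
Let $p$ be any prime and $h\ge1$. There are classes $\zeta_i\in\pi_{1-2i}L_{K(h)}S^0$, $1\le i\le h$, such that for every $1\le t\le h$ the map
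\[
(\zeta_A)\colon\bigvee_{A\subseteq\{1,\dots,h-t\}}\Sigma^{-d_A}L_{K(t)}S^0\longrightarrow L_{K(t)}L_{K(h)}S^0
\]
is an isogeny.
\end{thm*}

This is much more than a rational statement. The groups $\pi_*L_{K(t)}S^0$ are torsion in all but finitely many degrees, and their exponents are unbounded. The different heights assemble as follows.

\begin{thm*}[B]
For all $p$ and $h$ there is a tower
\[
L_{K(h)}S^0=X_h\to X_{h-1}\to\cdots\to X_0\to X_{-1}=0
\]
with isogenies
\[
\bigvee_{\max A=h-t}\Sigma^{-d_A}L_tS^0_p\longrightarrow\mathrm{fib}(X_t\to X_{t-1}),\qquad 0\le t\le h.
\]
\end{thm*}

\begin{thm*}[C]
For all $p$ and all $0<t_1<\dots<t_r$, there is an isomorphism of graded algebras
\[
\Q\otimes\pi_{-*}L_{K(t_1)}\cdots L_{K(t_r)}S^0\cong H^*\big(U(t_1)\times U(t_2-t_1)\times\dots\times U(t_r-t_{r-1});\Q_p\big).
\]
Inserting one more localization, at a height below $t_r$, corresponds to restriction to a block diagonal subgroup.
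\end{thm*}

\begin{rmk*}
Both departures from Hopkins' formulation are necessary. By \cite{Bea}, the isogenies cannot always be equivalences. By \cite{OAI1}, the tower cannot be replaced by a wedge; see Remark \ref{rmk:nonsplit}. We recall that a filtered form of the conjecture at large primes is treated in companion work to \cite{OAI1}. We have not consulted that work, and we claim no priority for the filtered formulation. We do not estimate $N$, and our method does not decide the integral Vanishing Conjecture.
\end{rmk*}

\subsection{General strategy}\label{subsec:strategy}
Put $K_h=\mathrm{GL}_h(\Z_p)$, and let $\HH_h\subseteq\PP^{h-1}$ be Drinfeld's symmetric space. Let $P\subseteq K_h$ be the stabilizer of a coordinate subspace $\PP^{t-1}$. Write $y_i\in H^{2i-1}_c(K_h;\Q_p)$ for the primitive classes and $\eps$ for the logarithm of the cyclotomic character.

We compare several cohomology theories for $BP_*BP$-comodules. Roughly, a set of classes is a \emph{$t$-basis} if it freely generates the $v_t$-periodic part of the theory over the classical $\Ext$-groups, up to bounded torsion (Definition \ref{def:basis}). Below, $A$ runs over the subsets of $\{1,\dots,h-t\}$. Each statement will be deduced from the next.
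\begin{enumerate}[label=\Roman*.]
\item The map in Theorem A is an isogeny.
\item Certain classes $x_A$ form a $t$-basis for the cohomology of $\G_h$.
\item The classes $y_A,\eps y_A$ form a $t$-basis on $[\HH_h/K_h]$.
\item They form a $t$-basis on $[\PP^{h-1}/K_h]$.
\item They form a $t$-basis on $[\HH_t/P]$.
\item The classes $1,\eps$ form a $t$-basis on $[\HH_t/K_t]$.
\end{enumerate}
\textbf{II$\implies$I} uses the horizontal vanishing line.

\noindent\textbf{III$\implies$II} is the two-tower method of \cite{BSSW} at height $h$. The same method at height $t$, with Morava's change of rings theorem, proves VI.

\noindent\textbf{IV$\implies$III} is the main step. By Scholze and Weinstein \cite{SW}, every point of $\PP^{h-1}$ is the Hodge-Tate period of a $p$-divisible group. We use this to extend the coefficients over the boundary of $\HH_h$. We then show that removing the boundary changes the cohomology only by torsion that is bounded \emph{uniformly in the internal degree}.

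\noindent\textbf{V$\implies$IV} holds because $v_t$-periodic coefficients are concentrated on the stratum of height $t$. The stratification by rational subspaces goes back to \cite{SS}, and its use through the Hodge-Tate period map to \cite{Sch15}.

\noindent\textbf{VI$\implies$V} is a Leray-Hirsch argument. The exterior algebra on $h-t$ classes appears as the cohomology of the Levi factor $K_{h-t}$ of $P$.

\subsection{Notations and Conventions}
We write $L_t$ for $E(t)$-localization, $M_t$ for the fiber of $L_t\to L_{t-1}$, and $S^0_p$ for the $p$-complete sphere. Morava $E$-theory is $E_h$, and $\G_h$ is the extended stabilizer group. We take the residue field to be $\F_{p^h}$ in topology and $\overline{\F}_p$ in geometry. By Galois descent this does not affect $H^*_c(\G_h;-)$. For a complex $C$, put $C[\eps]=C\oplus C[-1]$.

\section{Reduction to algebra}
\subsection{Isogenies}
A family of abelian groups is \textbf{bounded} if one power of $p$ kills all its members. Bounded families form a Serre class, and $p$ is invertible in the quotient category. A map of families is an \textbf{isogeny} if it is invertible in that quotient.

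Our families of complexes will always be uniformly bounded below. Such a family is \textbf{negligible} if its groups $H^s$ form a bounded family for each $s$. The bound may depend on $s$. A map with negligible cone is again called an isogeny.

Given a negligible family, the following are also negligible families: the cones, products, filtered colimits, sequential homotopy limits, and cosimplicial totalizations formed from its members. For totalizations, the reason is that only finitely many cosimplicial degrees contribute to a given $H^s$.

\subsection{Cohomology theories for comodules}
Let $\VV$ be the exact category of evenly graded $BP_*BP$-comodules that are finite free over $BP_*$. These generate the category of even comodules \cite[\S1.4]{Hov04}. Hence $D^b(\VV)$ is a full subcategory of the derived category of comodules, and it contains the finitely presented even comodules. Put $\omega^k=\Sigma^{-2k}BP_*$ and $\mathbf 1=\omega^0$.

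A \textbf{theory} is an exact functor $\Theta\colon D^b(\VV)\to D(\Z_{(p)})$ sending $\VV$ into $D^{\ge0}$. It is enough to define it on $\VV$, provided short exact sequences go to fiber sequences. The first examples are
\[
\Psi(M)=R\Hom(\mathbf 1,M),\qquad \Psi_h(M)=R\Gamma\big(\G_h;(\pi_*E_h\otimes_{BP_*}M)_0\big),
\]
where the second complex is that of continuous cochains.

Fix $t\ge1$. Call $J=(p^{a_0},v_1^{a_1},\dots,v_{t-1}^{a_{t-1}})$ \textbf{admissible} if each generator is invariant modulo the preceding ones. Choose a power $v_t^a$ that is invariant modulo $J$, and set
\[
\Theta(k,J)=\colim_j\,\Theta\big(\omega^{k+ja(p^t-1)}/J\big),
\]
the colimit being taken along $v_t^a$. We regard this as a family indexed by all $k\in\Z$ and all admissible $J$. For example,
\[
H^s\Psi(k,J)=\Ext^{s,2k}_{BP_*BP}(BP_*,v_t^{-1}BP_*/J).
\]

A class $x\in H^d\Theta(\mathbf 1)$ defines natural maps $H^{s-d}\Psi(M)\to H^s\Theta(M)$ by $\phi\mapsto\Theta(\phi)(x)$. Hence a class $x\in H^d\Theta(\mathbf 1)[1/p]$ defines maps
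\[
\mu_x\colon H^{s-d}\Psi(k,J)\longrightarrow H^s\Theta(k,J)
\]
in the quotient category of families.

\begin{defn}\label{def:basis}
A finite set of homogeneous classes $x\in H^*\Theta(\mathbf 1)[1/p]$ is a \textbf{$t$-basis} of $\Theta$ if $\sum_x\mu_x$ is an isogeny for each $s$. A map of theories $\Theta\to\Theta'$ is a \textbf{$t$-isogeny} if $\Theta(k,J)\to\Theta'(k,J)$ is an isogeny of families.
\end{defn}

A set of classes is a $t$-basis if and only if its image under a $t$-isogeny is one. Morava's change of rings theorem \cite{Dev} gives $H^*\Psi(k,J)\cong H^*\Psi_t(k,J)$. Therefore
\begin{equation}\label{eq:CoR}
\{1\}\text{ is a $t$-basis of }\Psi_t.
\end{equation}

\begin{lem}\label{lem:cells}
Suppose $\Theta\to\Theta'$ is an isogeny on the family $(\omega^k)_k$, or on the family $(\omega^k/p^e)_{k,e}$. Then it is a $t$-isogeny.
\end{lem}
\begin{proof}
The first hypothesis implies the second. The object $\omega^k/J$ is an iterated cone of $2^{t-1}$ objects $\omega^{k'}/p^{a_0}$, with shifts between $0$ and $t-1$. These numbers do not depend on $J$. Now pass to the colimit.
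\end{proof}

\subsection{The homotopy fixed point spectral sequence}
Put $X=L_{K(h)}S^0$, with its spectral sequence $H^s_c(\G_h;\pi_*E_h)\Rightarrow\pi_*X$ \cite{DH}. By the Hopkins-Ravenel theorem \cite[Chapter 8]{Rav}, there is an $r$ such that all $r$-fold composites in the $E_h$-Adams tower of $L_hS^0$ are null. This persists after $K(h)$-localizing the tower and after smashing with any spectrum. All the resulting spectral sequences therefore converge, with $E_{r+1}=E_\infty$ and $E_\infty^{s,*}=0$ for $s\ge r$.

The center $\Z_p^\times\subseteq\G_h$ acts on $\pi_{2k}E_h$ with weight $\pm k$. For $k\neq0$, the cohomology in internal degree $2k$ is thus killed by a power of $p$ depending only on $k$. It follows that every class in $H^*\Psi_h(\mathbf 1)$ has a $p$-power multiple that is a permanent cycle, and that
\begin{equation}\label{eq:rational}
\Q\otimes\pi_{-*}X\cong H^*\Psi_h(\mathbf 1)[1/p].
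\end{equation}

Given classes $x_i\in H^{2i-1}\Psi_h(\mathbf 1)[1/p]$, choose $\zeta_i\in\pi_{1-2i}X$ detected by a $p$-power multiple of $x_i$. Define
\begin{equation}\label{eq:W}
W_j=\bigvee_{A\subseteq\{1,\dots,j\}}\Sigma^{-d_A}S^0_p,\qquad C_j=\mathrm{cofib}\big((\zeta_A)\colon W_j\to X\big).
\end{equation}

\begin{prop}[II$\implies$I]\label{prop:top}
Let $1\le t\le h$. Suppose that the products $x_A$, $A\subseteq\{1,\dots,h-t\}$, form a $t$-basis of $\Psi_h$. Then one power of $p$ kills $\pi_*L_{K(t)}C_{h-t}$ and $\pi_*M_tC_{h-t}$.
\end{prop}
\begin{proof}
Choose a tower of generalized Moore spectra $S^0/J$ of type $t$ as in \cite[\S4]{HSt}. Let $T_J$ be the $v_t$-telescope of $S^0/J$, so that $L_hT_J\simeq L_t(S^0/J)$.

Smash the Adams towers of $L_hS^0$ and of $X$ with $T_J$. The first spectral sequence has $E_2^{s,2k}=H^s\Psi(k,J)$, by the change of rings theorem \cite[Theorem 3.1]{HSa}. The second has $E_2^{s,2k}=H^s\Psi_h(k,J)$. Both vanish in odd internal degrees. The unit, followed by multiplication by $\zeta_A$, maps the first spectral sequence to the second and raises filtration by $d_A$. On $E_2$ this map is a nonzero multiple of $\mu_{x_A}$.

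Sum over $A$, and regard each line $E_2^{s,*}$ as a family indexed by $J$. By hypothesis, we have an isomorphism of $E_2$-pages in the quotient category. Hence we have one on $E_{r+1}=E_\infty$. Only finitely many lines contribute to the abutment, so
\[
\pi_*(W_{h-t}\wedge L_t(S^0/J))\longrightarrow\pi_*(X\wedge L_t(S^0/J))
\]
is an isogeny of families indexed by $J$. Thus one power of $p$ kills $\pi_*(L_tC_{h-t}\wedge S^0/J)$ for all $J$.

Finally, by \cite[Proposition 7.10]{HSt},
\[
L_{K(t)}Y\simeq\lim_J L_tY\wedge S^0/J,\qquad M_tY\simeq\colim_J L_tY\wedge D(S^0/J).
\]
Each $S^0/J$ is self-dual up to suspension. The claim follows, using the Milnor sequence for the limit.
\end{proof}

\section{Formal groups on projective space}
\subsection{Definitions}
We work on the v-site of perfectoid spaces over $\Q_p$ \cite{Sch17}. It carries the sheaves
\[
p\OO^+\subseteq\OO^\cc\subseteq\OO^+\subseteq\OO,
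\]
where $\OO^\cc$ consists of the functions of absolute value $<1$ at every rank one point.

We use the following standard facts \cite{Sch13}, \cite[\S14]{Sch17}.
\begin{itemize}
\item The sheaves $\OO^+/p^e$ and $\OO^\cc/p^e$ are \'etale, and $\OO^+=R\lim_e\OO^+/p^e$.
\item Being \'etale is a v-local condition. An \'etale sheaf vanishes if its geometric stalks do.
\item For \'etale sheaves, v-cohomology agrees with \'etale cohomology. It takes cofiltered limits of quasi-compact quasi-separated (qcqs) spaces to colimits.
\end{itemize}
In particular, for a qcqs rigid space $Y$ and a profinite set $T$,
\begin{equation}\label{eq:T}
R\Gamma(Y\times T,\OO^+/p^e)\simeq C(T,\Z)\otimes R\Gamma(Y,\OO^+/p^e).
\end{equation}

Let $\PP=\PP^{h-1}_{\Q_p}$ parametrize the rank one quotients $\OO^h\to\OO(1)$. For a $p$-divisible group $G$, put $\Lambda(G)=\Hom(G,\mu_{p^\infty})$. Pulling back the invariant differential gives the Hodge-Tate map $\Lambda(G)\to\omega_G$. We need the following case of the Scholze-Weinstein classification, stated in dual form.

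\begin{thm}[{\cite[Theorem B]{SW}}]\label{thm:SW}
Let $C/\Q_p$ be complete and algebraically closed. The functor $G\mapsto(\Lambda(G),\ \Lambda(G)\otimes C\to\omega_G[1/p])$ is an anti-equivalence from $p$-divisible groups over $\OO_C$ to pairs consisting of a finite free $\Z_p$-module $\Lambda$ and a quotient of $\Lambda\otimes C$.
\end{thm}

Thus a point $x\in\PP(C)$ determines a one-dimensional $p$-divisible group $G_x$ of height $h$, a basis of $\Lambda(G_x)$, and an isomorphism $\omega_{G_x}[1/p]\cong\OO(1)_x$. Write $\widehat G_x$ for its formal group.

An object $M\in\VV$ is a vector bundle on the moduli stack of formal groups. It assigns a finite projective module $M(F)$ to each formal group $F$ over a $\Z_{(p)}$-algebra. Over a $\Q$-algebra, the logarithm identifies $F$ with its Lie algebra. So $M(F)$ is then a functor of the line bundle $\omega_F$ alone, which we denote by $M_\Q(\omega_F)$.

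\begin{construction}\label{con:sheaf}
For $M\in\VV$, let $M^\cc$ be the following subsheaf of the vector bundle $M_\Q(\OO(1))$ on the v-site of $\PP$. A section belongs to $M^\cc$ if its value at each geometric rank one point $x$ lies in $\mathfrak m_C\cdot M(\widehat G_x)$. This subsheaf is $K_h$-equivariant and functorial in $M$.
\end{construction}

We do not claim that the groups $G_x$ form a family over a formal model of $\PP$. They do form a family v-locally, and this suffices.

\begin{lem}\label{lem:local}
The space $\PP$ has a v-cover by affinoid perfectoid spaces $S=\Spa(R,R^+)$ with the following property. There is a formal group $F$ over $R^\circ$, with $\omega_F[1/p]\cong\OO(1)$, that specializes to $\widehat G_x$ at every geometric rank one point $x$ of $S$. Consequently
\[
M^\cc|_S\cong M(F)\otimes_{R^\circ}\OO^\cc ,
\]
and $M\mapsto M^\cc$ is exact.
\end{lem}
\begin{proof}
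Every affinoid perfectoid space has a v-cover by a product of points. This is a space $\Spa(R,R^+)$ with $R^+=\prod_iC_i^+$ and $R=R^+[1/p]$, where the $C_i$ are algebraically closed. Here $R^\circ=\prod_i\OO_{C_i}$. Let $x_i\in\PP(C_i)$ be the given points.

Take the products of the coordinate rings of the $G_{x_i}[p^n]$. These are free of rank $p^{nh}$ over $R^\circ$ and define a one-dimensional $p$-divisible group $G$, with $h$ maps $G\to\mu_{p^\infty}$. The locus in $\mathrm{Spec}\,R$ where these maps form a basis of the finite \'etale group $G[p]^\vee$ is open and closed. It contains each $\mathrm{Spec}\,C_i$. Since $R\subseteq\prod C_i$, it is everything.

The Hodge-Tate map $R^h\to\omega_G[1/p]$ is therefore surjective at every point of $S$, and so it defines an element of $\PP(R)$. This element agrees with the given one over each $C_i$, hence equals it. By Theorem \ref{thm:SW}, $G$ specializes to $G_x$ at every geometric rank one point. Take $F$ to be the formal completion of $G$ along its identity section.
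\end{proof}

The lattice $\omega_{G_x}^{\otimes k}$ defines a norm $\|\cdot\|$ on $\OO(k)_x$, and $(\omega^k)^\cc$ is the sheaf of sections of norm $<1$. By Lemma \ref{lem:local}, the norm of a local section is a continuous function of the rank one generization of a point. Indeed, this holds on the cover, and v-covers induce quotient maps of topological spaces. The same applies to $\max(|p|,|v_1|,\dots,|v_{t-1}|)$, which does not depend on a choice of coordinate.

By exactness, $M\mapsto M^\cc$ extends to $D^b(\VV)$. For a v-stack $\mathcal Y$ over $[\PP/K_h]$, we obtain a theory
\[
\Phi_{\mathcal Y}(M)=R\Gamma(\mathcal Y,M^\cc).
\]
The ring $H^*\Phi_{\mathcal Y}(\mathbf 1)[1/p]=H^*(\mathcal Y,\OO^+)[1/p]$ receives two kinds of classes. One is $\eps\in H^1(\mathrm{Gal}_{\Q_p};\Z_p)$, the logarithm of the cyclotomic character. The others come from Lazard's isomorphism \cite{Laz}
\[
H^*_c(K_h;\Q_p)\cong H^*(\mathfrak{gl}_h;\Q_p)=\Lambda(y_1,\dots,y_h).
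\]
Here $y_i$ is the class of the antisymmetrization of $\mathrm{tr}(X_1\cdots X_{2i-1})$. This class is zero for $i>h$.

\subsection{The height stratification}
Let $Z_t\subseteq\PP$ be the union of the $\Q_p$-rational linear subspaces of dimension $t-1$, and put $Z_0=\emptyset$. As the image of $K_h\times\PP^{t-1}$, it is closed and stable under generization. By definition $\HH_h=\PP\setminus Z_{h-1}$. A point of $Z_t^\circ=Z_t\setminus Z_{t-1}$ lies on a unique rational $\PP^{t-1}$. Hence
\[
Z_t^\circ\cong K_h\times^P\HH_t,\qquad[Z_t^\circ/K_h]\cong[\HH_t/P].
\]

\begin{lem}\label{lem:strata}
For $x\in Z_t^\circ$, the reduction of $\widehat G_x$ modulo $\mathfrak m_C$ has height $t$. The restriction of $M^\cc$ to $[\HH_t/P]$ is the pullback of the sheaf $M^\cc$ constructed at height $t$ on $[\HH_t/K_t]$.
\end{lem}
\begin{proof}
We may assume that $x$ is the image of a point $\bar x\in\HH_t$. Its pair in Theorem \ref{thm:SW} is the sum of the pair of $\bar x$ and the pair $(\Z_p^{h-t},0)$. Thus $G_x=G_{\bar x}\times(\Q_p/\Z_p)^{h-t}$, and $\widehat G_x=\widehat G_{\bar x}$. The Hodge-Tate map is injective on $\Lambda(G_{\bar x})$, so $G_{\bar x}$ has no \'etale quotient. It is therefore connected of height $t$. The second statement follows because $M^\cc$ is defined pointwise.
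\end{proof}

\subsection{The two towers}
Let $\LT_h$ be the rigid generic fiber of $\mathrm{Spf}\,\pi_0E_h$. The Hodge-Tate period of the universal deformation gives the Faltings-Fargues isomorphism \cite[\S7.2]{SW}, \cite[\S3.9]{BSSW}
\begin{equation}\label{eq:towers}
[\LT_h/\G_h]\cong[\HH_h/K_h].
\end{equation}

\begin{thm}[{\cite[Theorems 3.9.3 and 6.2.4]{BSSW}}]\label{thm:BSSW}
The classes $1$ and $\eps$ induce isogenies of families, indexed by profinite sets $T$,
\[
C(T,\pi_0E_h)[\eps]\to R\Gamma(\LT_h\times T,\OO^+),\qquad C(T,\Z_p)[\eps]\to R\Gamma(\HH_h\times T,\OO^+).
\]
\end{thm}
In \cite{BSSW} this is phrased in terms of condensed cohomology groups.

\begin{prop}\label{prop:towers}
The classes $p$ and $p\eps$ induce a map of theories $\Psi_h[\eps]\to\Phi_{[\HH_h/K_h]}$. It is an isogeny on the family of all $M\in\VV$, and hence a $t$-isogeny for every $t$.
\end{prop}
\begin{proof}
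Put $M_E=(\pi_*E_h\otimes_{BP_*}M)_0$, a finite free $\pi_0E_h$-module. Under \eqref{eq:towers}, $M^\cc$ corresponds to $M_E\otimes_{\pi_0E_h}\OO^\cc$. Compute cohomology with the \v Cech nerve $\LT_h\times\G_h^\bullet$. By Theorem \ref{thm:BSSW}, the maps
\[
C(\G_h^j,M_E)[\eps]\to R\Gamma(\LT_h\times\G_h^j,M_E\otimes\OO^+)
\]
form an isogeny of families indexed by $j$ and $M$. Totalize, and compose with $p\colon\OO^+\to\OO^\cc$, whose cokernel is killed by $p$. The last assertion is Lemma \ref{lem:cells}.
\end{proof}

Applying both halves of Theorem \ref{thm:BSSW} to \eqref{eq:towers} gives an isomorphism of rings
\[
H^*\Psi_h(\mathbf 1)[1/p]\otimes\Lambda(\eps)\cong\Lambda(y_1,\dots,y_h,\eps).
\]
Define classes $x_i,x_i'\in H^*\Psi_h(\mathbf 1)[1/p]$ by
\begin{equation}\label{eq:x}
y_i=x_i+\eps x_i'.
\end{equation}
Reducing modulo $\eps$ recovers the main computation of \cite{BSSW}:
\begin{equation}\label{eq:t0}
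H^*\Psi_h(\mathbf 1)[1/p]=\Lambda(x_1,\dots,x_h).
\end{equation}
From now on, the $\zeta_i$ in \eqref{eq:W} are chosen using these $x_i$.

\begin{prop}[III$\implies$II]\label{prop:eps}
Let $A$ run over the subsets of $\{1,\dots,h-t\}$. If the classes $y_A,\eps y_A$ form a $t$-basis of $\Phi_{[\HH_h/K_h]}$, then the $x_A$ form a $t$-basis of $\Psi_h$.
\end{prop}
\begin{proof}
We have $y_A\equiv x_A$ modulo $\eps$, and $\eps y_A=\eps x_A$. Let $\mu^s$ be the map $\sum_A\mu_{x_A}$ with target $H^s\Psi_h(k,J)$. By Proposition \ref{prop:towers}, the hypothesis says that for each $s$ a matrix
\[
\begin{pmatrix}\mu^s&0\\ \ast&\pm\mu^{s-1}\end{pmatrix}
\]
is invertible in the quotient category. Hence $\mu^s$ is an epimorphism and $\mu^{s-1}$ is a monomorphism. As $s$ is arbitrary, every $\mu^s$ is invertible.
\end{proof}

\section{Removing the boundary}
This section proves the implication IV$\implies$III.

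\begin{thm}\label{thm:boundary}
The restriction maps
\[
R\Gamma(\PP\times T,(\omega^k)^\cc)\longrightarrow R\Gamma(\HH_h\times T,(\omega^k)^\cc)
\]
form an isogeny of families, indexed by $k\in\Z$ and profinite sets $T$. Consequently $\Phi_{[\PP/K_h]}\to\Phi_{[\HH_h/K_h]}$ is a $t$-isogeny for every $t$.
\end{thm}

For a closed subset $D\subseteq Y$, write $R\Gamma_D(Y,-)$ for the fiber of restriction to $Y\setminus D$. We use the same symbol $D$ for its preimage in $Y\times T$.

\subsection{Compact families of sections}
The next lemma is where it matters that we work over $\Q_p$ rather than over $C$.

\begin{lem}\label{lem:affinoid}
Let $Y$ be a smooth affinoid over $\Q_p$. Each cohomology group of the cone of $\OO^+(Y)[\eps]\to R\Gamma(Y,\OO^+)$ is killed by a power of $p$.
\end{lem}
\begin{proof}
By \cite[Proposition 6.16]{Sch13}, the classes $1$ and $\eps$ give $R\Gamma(Y,\OO)\simeq\OO(Y)[\eps]$. So the cohomology groups of the cone are $p$-power torsion. They are also derived $p$-complete. Such a group has bounded exponent \cite{Bha}.
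\end{proof}

Let $V\subseteq\HH_t$ be an affinoid open, with coordinates $z=(1,z_2,\dots,z_t)$. Let $m\ge1$, and let $L\subseteq\Hom(\Q_p^t,\Q_p^m)$ be compact. Put
\[
D=\{(z,w)\in V\times\Aff^m: w=\ell(z)\text{ for some }\ell\in L\}.
\]

\begin{lem}\label{lem:tubes}
The group $H^s_D(V\times\Aff^m\times T,\OO^+)$ is killed by a power of $p$ that depends only on $s$, on $m$, and on the isomorphism class of the affinoid $V$.
\end{lem}
\begin{proof}
For $r\in\Z$, consider the closed subsets
\[
B_{\ell,r}=\{|w_i-\ell_i(z)|<|p|^r\text{ for all }i\}\subseteq V\times\Aff^m.
\]

\emph{Step 1: one tube.} We claim that the image of
\begin{equation}\label{eq:tube}
H^s_{B_{\ell,r+e}}(V\times\Aff^m\times T,\OO^+/p^e)\longrightarrow H^s_{B_{\ell,r}}(V\times\Aff^m\times T,\OO^+/p^e)
\end{equation}
is killed by $p^N$, where $N$ depends only on $s$, $m$ and the isomorphism class of $V$. After a translation we may assume $\ell=0$.

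For $r'\ge r$, let $\mathcal U_{r',r}$ be the $m$-cube of affinoids $V\times Y_1\times\dots\times Y_m$. Here each $Y_i$ is either the disc $|w_i|\le|p|^r$ or the annulus $|p|^{r'}\le|w_i|\le|p|^r$. By excision and Mayer-Vietoris, the total fiber of $R\Gamma(-,\OO^+)$ on this cube is $R\Gamma_{B_{0,r'}}(\OO^+)$.

Expanding in Laurent series shows that the total fiber of $\OO^+(-)$ on the cube is $\mathcal N_{r'}[-m]$. Here $\mathcal N_{r'}$ is the $p$-completed free $\OO^+(V)$-module on the monomials
\[
\prod_{i=1}^m(p^{r'}/w_i)^{\alpha_i},\qquad\alpha_i\ge1.
\]
Neither total fiber changes upon restriction to $\mathcal U_{r',r'}$. Restriction to $\mathcal U_{r,r}$ induces the map that enlarges supports, and the inclusion $\mathcal N_{r'}\subseteq\mathcal N_r$. So the maps
\[
\mathcal N_r[\eps][-m]\longrightarrow R\Gamma_{B_{0,r}}(\OO^+)
\]
are compatible as $r$ varies.

The cubes $\mathcal U_{r,r}$ are all isomorphic, by scaling. By Lemma \ref{lem:affinoid} for their $2^m$ vertices, these maps form an isogeny of families. This remains true, uniformly in $e$ and $T$, after reducing modulo $p^e$ and applying \eqref{eq:T}. But $\mathcal N_{r+e}\subseteq p^e\mathcal N_r$, because $m\geq 1$. This proves the claim.

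\emph{Step 2: all tubes.} For $\ell\ne0$, the function $\ell(z)$ has no zero on $V$. By compactness there is an integer $c\ge0$ with
\[
|p|^{c}|\ell|\le\max_i|\ell_i(z)|\le|p|^{-c}|\ell|
\]
on $V$ for all $\ell$, where $|\ell|$ is the largest absolute value of a matrix entry. Put $D_r=\bigcup_{\ell\in L}B_{\ell,r}$. This is a finite union, and $\bigcap_rD_r=D$. Hence $R\Gamma_D=R\lim_rR\Gamma_{D_r}$.

Partition $L$ into congruence classes modulo $p^{r+e+c+1}$. If $\ell$ and $\ell'$ lie in the same class, then $B_{\ell',r+e+2c}\subseteq B_{\ell,r+e}$. If they lie in different classes, then $B_{\ell,r+e+2c}$ and $B_{\ell',r+e+2c}$ are disjoint. So $D_{r+e+2c}$ is a finite disjoint union of closed sets, each contained in a single $B_{\ell,r+e}$.

With coefficients in $\OO^+/p^e$, the map $H^s_{D_{r+e+2c}}\to H^s_{D_r}$ is therefore a sum of maps that factor through \eqref{eq:tube}. Its image is killed by $p^N$. Thus $p^N$ kills both $\lim$ and $\lim^1$ of the tower $(H^s_{D_r})_r$. This bounds $H^s_D(\OO^+/p^e)$ independently of $e$, $T$, $L$ and $c$. Now take $R\lim_e$.
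\end{proof}

\subsection{The norm on the Hodge bundle}
We recall the semistable model of $\HH_t$ \cite{Dri}. The space $\HH_t$ is covered by affinoids $V_\sigma$, indexed by the simplices of the Bruhat-Tits building, with $V_\sigma\cap V_\tau=V_{\sigma\cap\tau}$. The group $\mathrm{GL}_t(\Q_p)$ permutes them with \emph{finitely many orbits}. The ring $\OO^+(V_\sigma)$ is a regular domain, in which $p=\xi_0\cdots\xi_d$ is a product of prime elements.

The norm $\|\cdot\|$ is not $\mathrm{GL}_t(\Q_p)$-invariant. The next lemma nevertheless trivializes all its powers on all the $V_\sigma$, with the same error.

\begin{lem}\label{lem:norm}
For every $\sigma$ and every $k\in\Z$, there is a section $f$ of $\OO(k)$ on $V_\sigma$ with $|p|\le\|f\|\le1$.
\end{lem}
\begin{proof}
The coordinate $z_1$ is a nowhere vanishing section of $\OO(1)$ on $V=V_\sigma$. We first show that a positive power of $\|z_1\|$ is the absolute value of a unit on $V$.

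By \eqref{eq:towers}, there is a $\G_t$-torsor $V_\infty\to V$ with a map $V_\infty\to\LT_t$. Let $u$ generate the invariant differentials of the universal deformation. Then $\phi=z_1/u$ is a unit on $V_\infty$, and $|\phi|=\|z_1\|$. Since $V_\infty$ is quasi-compact, we may rescale $z_1$ so that $|p|^b\le|\phi|\le1$ for some $b$.

The class of $\phi$ in $\OO^+/p^{b+2}$ descends to a finite \'etale cover $V'\to V$. \'Etale locally on $V'$, it lifts to units $\phi_i$ with $\phi_i/\phi_j\in1+p^2\OO^+$. The obstruction to gluing these lies in
\[
H^1_{\text{\'et}}(V',1+p^2\OO^+)\cong H^1_{\text{\'et}}(V',\OO^+),
\]
where the isomorphism is given by $p^{-2}\log$. This group is $p$-power torsion, because $H^1_{\text{\'et}}(V',\OO)=0$. Hence some $\|z_1\|^{p^j}$ is the absolute value of a unit on $V'$. The norm of this unit along $V'\to V$ is the required unit on $V$.

Every unit on $V$ is a monomial in the $\xi_i$ times a unit of $\OO^+(V)$. Therefore $\|z_1\|=\prod_i|\xi_i|^{b_i}$ with $b_i\in\Q$. Put
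\[
f=z_1^k\prod_i\xi_i^{-\lfloor kb_i\rfloor}.
\]
Then $\|f\|=\prod_i|\xi_i|^{kb_i-\lfloor kb_i\rfloor}$, which lies between $\prod_i|\xi_i|=|p|$ and $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Remove the strata one at a time. It suffices to show, for $1\le t<h$, that the family
\[
R\Gamma_{Z_t^\circ}\big((\PP\setminus Z_{t-1})\times T,(\omega^k)^\cc\big)
\]
is negligible. Put $m=h-t$, and use coordinates $[z:w]=[z_1:\dots:z_t:w_1:\dots:w_m]$.

Sort the rational subspaces by their reductions modulo $p$. This writes $Z_t^\circ$ as a finite disjoint union of closed subsets, each a $K_h$-translate of
\[
D=\{[z:w]:[z]\in\HH_t,\ w=\ell(z)\text{ for some }\ell\in p\Hom(\Z_p^t,\Z_p^m)\}.
\]
By excision we may compute $R\Gamma_D$ in the open set $\{[z:w]:z\neq 0,\ [z]\in\HH_t\}$. This is a vector bundle over $\HH_t$, trivialized by $z_1$. Using the \v Cech complex of the cover $(V_\sigma)$, we are reduced to the family
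\[
R\Gamma_{D_\sigma}\big(V_\sigma\times\Aff^m\times T,(\omega^k)^\cc\big),
\]
indexed by $\sigma$, $k$ and $T$. Here $D_\sigma$ is the part of $D$ over $V_\sigma$.

Pull back the section $f$ of Lemma \ref{lem:norm} to $V_\sigma\times\Aff^m$. The maps $(z,w)\mapsto(z,w+\ell(z))$ belong to $K_h$ and fix $f$. So by Lemma \ref{lem:strata}, $|p|\le\|f\|\le1$ on all of $D_\sigma$. By continuity, $|p|^2<\|f\|<|p|^{-1}$ on an open neighborhood of $D_\sigma$. On this neighborhood,
\[
pf\,\OO^+\subseteq(\omega^k)^\cc\subseteq p^{-2}f\,\OO^+.
\]
The neighborhood depends on $k$, but by excision this does not matter. Up to an error killed by $p^3$, we may therefore replace the coefficients by $\OO^+$. Now Lemma \ref{lem:tubes} applies, and its bound is uniform because the $V_\sigma$ fall into finitely many isomorphism classes.

For the last assertion, take $T=K_h^j$, totalize, and apply Lemma \ref{lem:cells}.
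\end{proof}

\section{The stratum of height $t$}
\subsection{Localization}
Fix $1\le t\le h$ and put $m=h-t$.

\begin{prop}[V$\implies$IV]\label{prop:localize}
The restriction $\Phi_{[\PP/K_h]}\to\Phi_{[\HH_t/P]}$ is a $t$-isogeny.
\end{prop}
\begin{proof}
We factor the map through $\Phi_{[Z_t/K_h]}$. Choose a $p$-typical coordinate on the formal group $F$ of Lemma \ref{lem:local}. Then $(\omega^k/J)^\cc$ is v-locally the Koszul complex of $v_1^{a_1},\dots,v_{t-1}^{a_{t-1}}$ on $\OO^\cc/p^{a_0}$. Its cohomology sheaves are \'etale and lie in degrees $[1-t,0]$.

The spaces $\PP\times K_h^j$ and $Z_t\times K_h^j$ are qcqs. So on $[\PP/K_h]$ and on $[Z_t/K_h]$, the complex $\Phi(k,J)$ is the cohomology of
\[
\colim_j\big(\omega^{k+ja(p^t-1)}/J\big)^\cc.
\]
At a point outside $Z_t$ we have $|v_t|<1$, by Lemma \ref{lem:strata}. So $v_t$ is nilpotent modulo $p^{a_0}$ there, and the stalk of the colimit is zero. Hence $\Phi_{[\PP/K_h]}(k,J)\simeq\Phi_{[Z_t/K_h]}(k,J)$.

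It remains to remove $Z_{t-1}$ from $Z_t$. Consider the $K_h$-stable open set
\[
U=\{\max(|p|,|v_1|,\dots,|v_{t-1}|)^{\max_ia_i}>|p|\}.
\]
It contains $Z_{t-1}$, again by Lemma \ref{lem:strata}. At each geometric point of $U$, one of the $v_i^{a_i}$ divides $p$ in $\OO_C$. So $p$ kills the cohomology sheaves of $(\omega^k/J)^\cc$ on $U$. By excision, $p^t$ kills its cohomology on $[Z_t/K_h]$ with supports in $Z_{t-1}$. This bound is independent of $k$ and $J$, and it passes to the colimit.
\end{proof}

\begin{prop}[VI and VI$\implies$V]\label{prop:LH}
The classes $y_A,\eps y_A$ with $A\subseteq\{1,\dots,m\}$ form a $t$-basis of $\Phi_{[\HH_t/P]}$.
\end{prop}
\begin{proof}
By \eqref{eq:CoR} and Proposition \ref{prop:towers} at height $t$, the set $\{1,\eps\}$ is a $t$-basis of $\Phi_{[\HH_t/K_t]}$.

The kernel of $P\to K_t$ is $Q=\Hom(\Z_p^m,\Z_p^t)\rtimes K_m$. The center of $\mathfrak{gl}_m$ acts with nonzero weight on the positive degree cohomology of the abelian Lie algebra $\Hom(\Q_p^m,\Q_p^t)$. Lazard's isomorphism therefore gives $H^*_c(Q;\Q_p)=H^*(\mathfrak{gl}_m;\Q_p)$, and the restrictions of the $y_A$ form a basis. Rescale the $y_A$ so that they lift to $H^*_c(K_h;\Z_p)$. Each $H^s_c(Q;\Z_p)$ is finitely generated. So the cone $\mathcal E$ of
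\[
(y_A)\colon\bigoplus_A\Z_p[-d_A]\longrightarrow R\Gamma(Q;\Z_p)
\]
has finite cohomology in each degree.

Let $\pi\colon[\HH_t/P]\to[\HH_t/K_t]$ be the projection, and put $\mathcal F=(\omega^k/p^e)^\cc$. Cup product gives a map
\[
(y_A)\colon\bigoplus_A\mathcal F[-d_A]\longrightarrow R\pi_*\pi^*\mathcal F.
\]
After pulling back to $\HH_t$, the map $\pi$ becomes the projection $\HH_t\times BQ\to\HH_t$. Since $\mathcal F$ is \'etale, the cone becomes $\mathcal E\otimes^L_{\Z_p}\mathcal F$. Its cohomology sheaf in each degree is killed by a power of $p$ independent of $k$ and $e$. Take cohomology and apply Lemmas \ref{lem:strata} and \ref{lem:cells}. We find that
\[
(y_A)\colon\bigoplus_A\Phi_{[\HH_t/K_t]}[-d_A]\longrightarrow\Phi_{[\HH_t/P]}
\]
is a $t$-isogeny, which proves the claim.
\end{proof}

\subsection{Conclusions}
Proposition \ref{prop:LH}, Proposition \ref{prop:localize}, Theorem \ref{thm:boundary} and Proposition \ref{prop:eps}, applied in this order, prove statement II. It can be viewed as a $v_t$-periodic form of the Vanishing Conjecture, valid in all internal degrees up to bounded torsion.

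\begin{thm}\label{thm:alg}
Let $1\le t\le h$ and $s\ge0$. There is an $N$ such that, for all $k\in\Z$ and all admissible $J$, the kernel and cokernel of
\[
\bigoplus_{A\subseteq\{1,\dots,h-t\}}\Ext^{s-d_A,2k}_{BP_*BP}(BP_*,v_t^{-1}BP_*/J)\longrightarrow\big(v_t^{-1}H^s_c(\G_h;\pi_*E_h/J)\big)_{2k}
\]
are killed by $p^N$. The map is multiplication by fixed integral multiples of the classes $x_A$.
\end{thm}

\begin{proof}[Proof of Theorem A]
The cofiber of the map in question is $L_{K(t)}C_{h-t}$. Apply Theorem \ref{thm:alg} and Proposition \ref{prop:top}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Use the notation of \eqref{eq:W}, with $W_{-1}=0$, $C_{-1}=X$ and $L_{-1}=0$. Put $X_t=L_tC_{h-t-1}$. The maps in the tower are the composites
\[
X_t=L_tC_{h-t-1}\longrightarrow L_tC_{h-t}\longrightarrow L_{t-1}C_{h-t}=X_{t-1}.
\]
Taking fibers gives a cofiber sequence
\[
L_t(W_{h-t}/W_{h-t-1})\longrightarrow\mathrm{fib}(X_t\to X_{t-1})\longrightarrow M_tC_{h-t}.
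\]
The first term is the wedge in the statement. For $t\ge1$, one power of $p$ kills the homotopy of the last term, by Theorem \ref{thm:alg} and Proposition \ref{prop:top}. For $t=0$, the last term is $L_0C_h$, which vanishes by \eqref{eq:rational} and \eqref{eq:t0}.
\end{proof}

For Theorem C we must compare classes from different heights. Write $x_i^{(h)}$ for the class $x_i$ at height $h$, with $x_i^{(h)}=0$ for $i>h$. By \eqref{eq:rational}, we may regard it as an element of $\Q\otimes\pi_{1-2i}L_{K(h)}S^0$.

\begin{lem}\label{lem:relation}
If $1\le t<h$ and $i>h-t$, then $x_i^{(h)}$ and $x_i^{(t)}$ have the same image in $\Q\otimes\pi_*L_{K(t)}L_{K(h)}S^0$.
\end{lem}
\begin{proof}
All equalities in this proof hold after clearing denominators, and up to torsion bounded independently of $J$.

The trace cocycles are additive on block triangular matrices, and $y_i$ vanishes on $K_{h-t}$. So the restriction of $y_i$ to $P$ is inflated from $K_t$. Let $\eta_J,\eta_J'\in H^*\Psi(0,J)\cong H^*\Psi_t(0,J)$ be the reductions of the two classes in \eqref{eq:x} at height $t$. Then
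\[
y_i=\mu_1(\eta_J)\pm\mu_\eps(\eta_J')\quad\text{in }H^*\Phi_{[\HH_t/P]}(0,J).
\]
Both sides are defined on $[\PP/K_h]$, and they agree there by Proposition \ref{prop:localize}. Restrict to $[\HH_h/K_h]$ and take the first component in Proposition \ref{prop:towers}. This gives $x_i^{(h)}=\mu_1(\eta_J)$ in $H^*\Psi_h(0,J)$.

Hence the two homotopy classes agree in $\pi_{1-2i}(X\wedge T_J)$ modulo higher filtration. The higher filtration comes from a fixed finite set of nonzero internal degrees, so it is bounded. By the proof of Proposition \ref{prop:top}, the tower $\pi_*(X\wedge T_J)$ is isogenous to $\pi_*(W_{h-t}\wedge L_t(S^0/J))$. The latter groups are finite in each degree, so the $\lim^1$ term is bounded too. The difference of the two classes is therefore torsion in $\pi_*L_{K(t)}X$.
\end{proof}

\begin{proof}[Proof of Theorem C]
First, for $t\ge1$ the functor $L_{K(t)}$ preserves isogenies between $E(h)$-local spectra. Indeed, suppose $p^N\pi_*C=0$. The spectrum $S^0/J$ has $2^t$ cells, so $p^{2^tN}$ kills $\pi_*(C\wedge S^0/J)$. It then kills $\pi_*(C\wedge T_J)$, and $L_{K(t)}C=\lim_JC\wedge T_J$.

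Put $t_0=0$. Apply Theorem A repeatedly, starting from the innermost pair of localizations, and finish with \eqref{eq:t0}. We find that $\Q\otimes\pi_*L_{K(t_1)}\cdots L_{K(t_r)}S^0$ is the exterior algebra over $\Q_p$ on the classes
\[
x_i^{(t_j)},\qquad1\le j\le r,\quad1\le i\le t_j-t_{j-1}.
\]
By Lemma \ref{lem:relation}, the difference $x_i^{(t_j)}-x_i^{(t_{j-1})}$ vanishes for $i>t_j-t_{j-1}$. The remaining differences therefore also form a set of exterior generators. Send them to the standard primitive generators of $H^*(U(t_j-t_{j-1});\Q_p)$.

Under this isomorphism, $x_i^{(t_j)}$ is the restriction of the $i$-th primitive class of $U(t_j)$ to the product of the first $j$ blocks. This description is unchanged when a height is inserted, which proves the last assertion.
\end{proof}

\begin{rmk}\label{rmk:nonsplit}
For $h\ge3$, the degree $3$ class of $U(h)$ restricts nontrivially to $U(h-1)\times U(1)$. By Theorem C, the map $L_0X\to L_0L_{K(h-1)}X$ is nonzero on $\pi_{-3}$. It would be zero for the wedge in Hopkins' conjecture. So the obstruction found in \cite{OAI1} for $h=3$ and $p\ge5$ occurs at all $h\ge3$ and all primes, and it persists up to isogeny.
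\end{rmk}

\begin{rmk}
Let $Y$ belong to the exotic Picard group $\kappa_h$ studied in \cite{CZ}. A $p$-power multiple of a generator of $E_2^{0,0}(Y)\cong\Z_p$ is a permanent cycle. It gives a map $L_{K(h)}S^0\to Y$, which is an isogeny by the vanishing line. Hence Theorems A and B also hold with $Y$ in place of $L_{K(h)}S^0$.
\end{rmk}

\end{document}
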